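\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\theoremstyle{plain}
\newtheorem{lemm}[defi]{Lemma}
\newtheorem{theo}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{coro}[defi]{Corollary}
\newtheoremstyle{maintheorem}{}{}{\itshape}{}{\bfseries}{}{.5em}{#1 \thmnote{#3}.}
\theoremstyle{maintheorem}
\newtheorem*{mainthm}{Theorem}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\FP}{\mathrm{FP}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Wh}{Wh}
\let\leq\leqslant
\let\geq\geqslant
\let\phi\varphi
\let\epsilon\varepsilon

\begin{document}

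\title{Asymptotic Morse numbers of cusped arithmetic hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 57R65; Secondary 20J05, 22E40, 57K32}

\begin{abstract}
We determine the asymptotic Morse number of every non-compact arithmetic hyperbolic manifold $M$ of dimension at least $8$. For each $\epsilon>0$, some cover of finite degree $d$ can be built from at most $(|\chi(M)|+\epsilon)d$ handles. In odd dimensions, the number of handles is therefore sublinear in the volume.

We also show that there are infinitely many hyperbolic $7$-manifolds of finite volume with a bounded number of handles. The proofs combine homology over skew fields of all characteristics with an induction over totally geodesic hypersurfaces.
\end{abstract}

\maketitle

\section{Introduction}

Chen~\cite{Chen} recently proved that a hyperbolic manifold of finite volume with virtually RFRS fundamental group satisfies the Singer conjecture over every field: its agrarian Betti numbers vanish outside the middle dimension. Hence homology does not force the finite covers of such a manifold to have many more handles than their Euler characteristics require. In this article we construct covers that do have so few handles.

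\subsubsection*{The invariant}
A hyperbolic manifold $M$ of finite volume is the interior of a compact manifold. The \emph{Morse number} $\mu(M)$ is the least number of handles in a handle decomposition of this compact manifold. Such a decomposition gives a proper Morse function $M\to[0,\infty)$ with $\mu(M)$ critical points. The \emph{asymptotic Morse number} is
\[
\mu_\infty(M)=\inf_{M'\to M}\frac{\mu(M')}{\deg(M'\to M)},
\]
where the infimum runs over connected finite covers. Clearly $\mu_\infty(M)\geq|\chi(M)|$, and the $L^2$-Morse inequalities of Novikov--Shubin give exactly the same bound. The problem is whether this bound is sharp. It belongs to the questions on the growth of topology in covers raised by Gromov~\cite[Section~8]{Gromov}; for cells in place of handles, see the volume gradients of Bridson--Kochloukova~\cite{BK}.

In odd dimensions, a virtual fibration over the circle gives $\mu_\infty(M)=0$. This settles dimension $3$, by the work of Agol~\cite{Agol13} and Wise. It also settles the commensurability class of the fibred $5$-manifold of Italiano--Martelli--Migliorini~\cite{IMM5}. In even dimensions, perfect circle-valued Morse functions play the same role. Examples were found by Battista--Martelli~\cite{BM} in dimension $4$ and by Italiano--Migliorini~\cite{IM} in dimension $6$. All of these examples above dimension $3$ come from particular right-angled polytopes, and such polytopes exist only in bounded dimension.

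\subsubsection*{The results}
Our main theorem applies in all large dimensions and to every non-compact arithmetic commensurability class.

\begin{mainthm}[\ref{theo:main}]
Let $M$ be a non-compact arithmetic hyperbolic manifold of dimension $n\geq8$. Then $\mu_\infty(M)=|\chi(M)|$. In particular, $\mu_\infty(M)=0$ when $n$ is odd.
\end{mainthm}

In dimension $7$ we obtain a stronger conclusion for the standard lattice.

\begin{mainthm}[\ref{theo:seven}]
Let $M$ be a hyperbolic $7$-manifold whose fundamental group is commensurable with $O(7,1;\ZZ)$. Then $M$ has finite covers of arbitrarily large degree and uniformly bounded Morse number.
\end{mainthm}

We do not prove that any of these manifolds virtually fibres. For closed manifolds we obtain only a reduction. Theorem~\ref{theo:criterion} shows that if $n\geq7$ and $\pi_1(M)$ is virtually RFRS, then $\mu_\infty(M)=|\chi(M)|$ holds exactly when $\pi_1(M)$ has finite index subgroups with presentations of sublinear size.

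\subsubsection*{The method}
Agrarian Betti numbers, that is, dimensions of homology with coefficients in a skew field, were introduced by Henneke--Kielak~\cite{HK}. By theorems of Kielak~\cite{Kielak} and Fisher~\cite{Fisher}, their vanishing gives virtual algebraic fibrations over each field. Fisher--Italiano--Kielak~\cite{FIK} treated all fields at once by successive perturbations, as we do in Proposition~\ref{prop:fields}.

Such fibrations need not have good finiteness properties over $\ZZ$. Nevertheless, we show in Section~\ref{sec:agrarian} that the associated cyclic covers have integral resolutions of bounded rank in the relevant degrees. We also control the stably free module that remains in the middle dimension.

Homology does not bound the number of relators. In Section~\ref{sec:lattices} we bound it by an induction that starts from the fibred $5$-manifold of~\cite{IMM5}. The inductive step is a rebuilding argument of the kind used by Ab\'ert--Bergeron--Fr\k{a}czyk--Gaboriau~\cite{ABFG}, applied to the nerve of an arrangement of hyperplanes. Section~\ref{sec:handles} turns these estimates into handle decompositions.

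\section{Cheap groups}

Given an epimorphism $\phi\colon H\to\ZZ$ and an integer $r\geq1$, we write $H_r=\phi^{-1}(r\ZZ)$.

\subsection{Definition and first examples}

\begin{defi}
A group $G$ is \emph{$l$-cheap} if for every $\epsilon>0$ some subgroup $H$ of finite index has a classifying space with at most $\epsilon|G:H|$ cells of dimension at most $l$.
\end{defi}

If $H$ has this property for a given $\epsilon$, then so does every finite index subgroup of $H$, since cells lift to covers. Hence $l$-cheapness is a commensurability invariant. Infinite residually finite groups are $0$-cheap.

\begin{lemm}\label{lemm:torus}
If the kernel $N$ of an epimorphism $\phi\colon H\to\ZZ$ is of type $\mathrm F_l$, then the groups $H_r$ have classifying spaces with a bounded number of cells of dimension at most $l$. In particular, $H$ is $l$-cheap.
\end{lemm}
\begin{proof}
Fix a classifying space for $N$ with finite $l$-skeleton. Each $H_r$ is classified by the mapping torus of a cellular selfmap of this space.
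\end{proof}

\subsection{Actions on simply connected complexes}

\begin{prop}\label{prop:combination}
Let $G$ act cocompactly on a simply connected $2$-complex $X$, so that the stabiliser $G_\sigma$ of each cell $\sigma$ fixes $\sigma$ pointwise. Suppose that each $G_\sigma$ is $(2-\dim\sigma)$-cheap, and that its finite index subgroups are separable in $G$. Then $G$ is $2$-cheap.
\end{prop}
\begin{proof}
Let $\sigma$ run over representatives of the $c$ orbits of cells, and fix $\epsilon>0$. By separability, there is a normal subgroup $H\leq G$ of finite index such that each $H_\sigma=H\cap G_\sigma$ has a classifying space with at most $\epsilon|G_\sigma:H_\sigma|$ cells of dimension at most $2-\dim\sigma$. The orbit $G\sigma$ splits into $|G:H|/|G_\sigma:H_\sigma|$ orbits of $H$, all with stabilisers isomorphic to $H_\sigma$.

The Borel construction $EH\times_HX$ has fundamental group $H$. By the rebuilding lemma~\cite[Section~6.1]{Geoghegan}, it is homotopy equivalent to a complex with one cell of dimension $\dim\sigma+\dim\tau$ for each $H$-orbit of cells $\sigma$ and each cell $\tau$ of the chosen classifying space of its stabiliser. This complex has at most $c\epsilon|G:H|$ cells of dimension at most $2$. Attaching cells of dimension at least $3$ makes it aspherical.
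\end{proof}

\section{Agrarian homology and small resolutions}\label{sec:agrarian}

\subsection{Agrarian Betti numbers and fibring}
We refer to Agol~\cite{Agol08} for RFRS groups. The class is closed under taking subgroups, and a non-trivial finitely generated RFRS group maps onto $\ZZ$. If $G$ is RFRS and $\FF$ is a field, then $\FF G$ embeds in a Hughes-free skew field $\mathcal D_{\FF G}$~\cite{Jaikin}. The associated agrarian Betti numbers are
\[
b_j^{(2)}(G;\FF)=\dim_{\mathcal D_{\FF G}}H_j(G;\mathcal D_{\FF G}).
\]
They scale with the index on passing to finite index subgroups, and so extend to virtually RFRS groups. For $\FF=\QQ$ they are the $L^2$-Betti numbers.

\begin{theo}[\cite{Chen}]\label{theo:chen}
Let $M$ be a complete hyperbolic $n$-manifold of finite volume with virtually RFRS fundamental group. Then $b_j^{(2)}(\pi_1(M);\FF)=0$ for every field $\FF$ and every $j\neq n/2$.
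\end{theo}

Let $G$ be of type $\mathrm F$ and let $R$ be a commutative ring. We use the homological invariants $\Sigma^l(G;R)$ and the homotopical invariant ${}^*\Sigma^2(G)$ of Bieri--Neumann--Strebel--Renz, regarded as cones in $H^1(G;\RR)\smallsetminus\{0\}$. We need the following standard facts; see~\cite{BR,Renz,MMV}, and~\cite{Fisher} for general coefficients.
\begin{enumerate}
\item These sets are open. A character lies in one of them if and only if its restriction to a given finite index subgroup lies in the corresponding set.
\item The kernel of an epimorphism $\phi\colon G\to\ZZ$ is of type $\FP_l(R)$ if and only if $\pm\phi\in\Sigma^l(G;R)$. It is finitely presented if and only if $\pm\phi\in{}^*\Sigma^2(G)$.
\item If $\phi\in\Sigma^l(G;\QQ)$, then $\phi\in\Sigma^l(G;\ZZ[1/m])$ for some $m\geq1$.
\end{enumerate}
For (3), recall that membership of $\Sigma^l$ is certified by a valuation-raising chain endomorphism of the $l$-skeleton of a resolution. Such an endomorphism has only finitely many coefficients.

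\begin{theo}[{\cite[Theorem~5.2]{Kielak}, \cite[Section~5]{Fisher}}]\label{theo:fisher}
Let $G$ be a non-trivial RFRS group of type $\mathrm F$, and let $\FF$ be a field with $b_j^{(2)}(G;\FF)=0$ for $j\leq l$. Then there are a finite index subgroup $H$ and an open set $U=-U\subseteq\Sigma^l(H;\FF)$ whose closure contains the image of $H^1(G;\RR)$.
\end{theo}

For $m\geq1$, let $\cR_m$ be the finite set of rings consisting of $\ZZ[1/m]$ and the fields $\FF_p$ with $p\mid m$.

\begin{prop}\label{prop:fields}
Let $G$ be a non-trivial RFRS group of type $\mathrm F$ with $b_j^{(2)}(G;\FF)=0$ for all $j\leq l$ and all prime fields $\FF$. Then there are a finite index subgroup $H$, an integer $m\geq1$ and an epimorphism $\phi\colon H\to\ZZ$ whose kernel is of type $\FP_l(R)$ for every $R\in\cR_m$. If $G$ maps onto $\ZZ$ with finitely presented kernel, then $\ker\phi$ can be taken to be finitely presented.
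\end{prop}
\begin{proof}
Start with a non-zero character $\psi$ of $G$. For the last assertion, choose it so that $\pm\psi\in{}^*\Sigma^2(G)$. By Theorem~\ref{theo:fisher}, after passing to a finite index subgroup and perturbing $\psi$, both $\psi$ and $-\psi$ lie in $\Sigma^l(-;\QQ)$. Hence they lie in $\Sigma^l(-;\ZZ[1/m])$ for some $m$.

Now apply Theorem~\ref{theo:fisher} in the same way to $\FF_p$, for each prime $p\mid m$ in turn. By (1), small enough perturbations preserve all the conditions obtained earlier. Finally, perturb $\psi$ to a rational character, rescale it and use (2).
\end{proof}

\subsection{From fields to integers}
Unless stated otherwise, chain complexes are bounded below and consist of free modules. Let $s_l(C)$ be the least total rank in degrees at most $l$ of a complex homotopy equivalent to $C$. The quantity $s_l$ of the cone of a map $E\to C$ is at most $s_l(C)+s_l(E)$. Consequently, in a short exact sequence of complexes, $s_l$ of any term is at most the sum of the values of $s_{l+1}$ on the other two.

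\begin{lemm}\label{lemm:lowest}
Let $C$ be a complex with $H_i(C)=0$ for $i<j$. Then $H_j(C)$ is generated by $s_j(C)$ elements. For every commutative ring $R$, we have $H_i(R\otimes C)=0$ for $i<j$ and $H_j(R\otimes C)=R\otimes H_j(C)$.
\end{lemm}
\begin{proof}
The $j$-cycles form a direct summand of $C_j$, and $C$ is the direct sum of a contractible complex and a complex whose lowest term is this summand. This gives the second assertion. Applying it to a complex that realises $s_j(C)$ gives the first.
\end{proof}

We shall often use the following step. Let $E\to C$ be a chain map whose cone is acyclic in degrees below $j$. Adding one basis element to $E_j$ for each generator of the $j$-th homology of the cone makes the cone acyclic in degree $j$ as well. Continuing through all degrees produces a homotopy equivalence.

Performing this step for two complexes at once, and using Lemma~\ref{lemm:lowest}, shows that $s_l(C\oplus C')<\infty$ implies $s_l(C)<\infty$.

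\begin{lemm}\label{lemm:local}
Let $C$ be a complex of finitely generated free $\ZZ\Gamma$-modules in non-negative degrees. Put $B=\sum_{R\in\cR_m}s_l(R\otimes C)$ and $\nu=|\cR_m|$. Then there is a complex $E$ in degrees $0,\dots,l$, of total rank at most $(\nu+1)^{l+1}B$, and a map $E\to C$ whose cone is acyclic in degrees at most $l$. In particular, $s_l(C)\leq(\nu+1)^{l+1}B$.
\end{lemm}
\begin{proof}
Suppose that $E$ has been built in degrees below $j\leq l$, with total rank $e$ and with cone acyclic below $j$. Let $K$ be the $j$-th homology of the cone. By Lemma~\ref{lemm:lowest}, the module $K$ is finitely generated, and $R\otimes K$ is generated by $s_l(R\otimes C)+e$ elements for each $R\in\cR_m$. We may take all these elements to come from $K$.

Let $Q$ be the quotient of $K$ by the submodule that these $B+\nu e$ elements generate. Since $Q$ is finitely generated and $Q[1/m]=0$, a power of $m$ annihilates $Q$. On the other hand, $Q=pQ$ for every prime $p\mid m$, so $Q=mQ$. Hence $Q=0$.

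We can therefore extend $E$ to degree $j$ with total rank at most $(\nu+1)e+B$, and the bound follows by induction.
\end{proof}

\begin{theo}\label{theo:bounded}
Let $C$ be a finite free $\ZZ H$-resolution of $\ZZ$ of length $n$. Let $\phi\colon H\to\ZZ$ be an epimorphism whose kernel $N$ is of type $\FP_l(R)$ for every $R\in\cR_m$.
\begin{enumerate}
\item The numbers $s_l(C)$, computed over $\ZZ H_r$, are bounded independently of $r$.
\item If $l\geq n+2$, then over $\ZZ H_r$ the complex $C$ is homotopy equivalent to a finite free complex whose total rank is bounded independently of $r$.
\end{enumerate}
\end{theo}
\begin{proof}
(1) Fix a free $RN$-resolution $F$ of $R$ that is finitely generated in degrees at most $l$. The algebraic mapping torus of $F$ is a free $RH_r$-resolution of $R$, and so is homotopy equivalent to $R\otimes C$. Its ranks do not depend on $r$. Now apply Lemma~\ref{lemm:local} with $\Gamma=H_r$.

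(2) We use Ranicki's Mayer--Vietoris presentation~\cite{Ranicki}. Choose $t\in H$ with $\phi(t)=1$. For $h\in H$ and a basis element $e$ of $C$, call $\phi(h)$ the \emph{level} of $he$. The differential changes levels by at most some constant $b$. Let $C^+$ be spanned in degree $j$ by the elements of level at least $-b(n-j)$, and $C^-$ by those of level at most $b(n-j)$. These are $\ZZ N$-subcomplexes, and $S_r=C^+\cap t^rC^-$ is finite free over $\Lambda=\ZZ N$. There are exact sequences
\begin{gather}
0\to S_r\to C^+\oplus t^rC^-\to C\to0,\label{eq:slab}\\
0\to\Ind_N^{H_r}t^rS_0\to\Ind_N^{H_r}S_r\to C\to0,\label{eq:mv}
\end{gather}
where the first map in \eqref{eq:mv} is $1\otimes x\mapsto1\otimes x-t^r\otimes t^{-r}x$. By \eqref{eq:mv}, it suffices to prove that $S_r$ is homotopy equivalent to a finite free complex of bounded rank.

Let $R\in\cR_m$, and work over $RN$. Sequence \eqref{eq:slab} with $r=0$ shows that $s_{n+1}(R\otimes C^\pm)$ is finite. The complex $t^rC^-$ is a twist of $C^-$ by an automorphism of $N$, so \eqref{eq:slab} bounds $s_n(R\otimes S_r)$ independently of $r$.

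Lemma~\ref{lemm:local} now gives a complex $E_r$ of bounded rank in degrees $0,\dots,n$, and a map $E_r\to S_r$ whose cone is acyclic in these degrees. The cone is a finite free complex of length at most $n+1$, so its top homology $P_r$ is stably free. Thus $S_r$ is homotopy equivalent to the projective complex obtained from $E_r$ by adding $P_r$ in degree $n+1$.

The Wang sequence gives $\chi(C)=0$, since $N$ has finite rational Betti numbers. The quotient $S_{r+1}/S_r$ has the same ranks as $C$. Hence $\chi(S_r)$ is constant, and the rank $\rho_r$ of $P_r$ is bounded.

In a bounded contractible complex of projectives, the sums of the odd and of the even terms are isomorphic. Apply this to the iterated cone that expresses $S_{r+1}$ as an extension of $S_{r+1}/S_r$ by $S_r$. We obtain $P_r\oplus\Lambda^{a}\cong P_{r+1}\oplus\Lambda^{a'}$ with $a$ and $a'$ bounded. So for all large $u$, independently of $r$,
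\[
P_r\oplus\Lambda^{u-\rho_r}\cong P_{r+1}\oplus\Lambda^{u-\rho_{r+1}}.
\]
Choose $u$ so large that $P_0\oplus\Lambda^{u-\rho_0}$ is free. Then all these modules are free of rank $u$. Adding $\Lambda^{u-\rho_r}$ in degrees $n+1$ and $n+2$ gives the required complex.
\end{proof}

\subsection{From resolutions to cells}

\begin{lemm}\label{lemm:cells}
Suppose that $\Gamma$ has a classifying space with $a$ cells of dimension at most $2$, and a free resolution $C$ of $\ZZ$ with $s_l(C)\leq b$. Then $\Gamma$ has a classifying space with at most $2^l(a+b)$ cells of dimension at most $l$.
\end{lemm}
\begin{proof}
Let $X$ be a $j$-complex with $c$ cells, fundamental group $\Gamma$ and $(j-1)$-connected universal cover, where $2\leq j<l$. Then $\pi_j(X)=H_j(\widetilde X)$ is the lowest homology, in degree $j+1$, of the cone of $C_*(\widetilde X)\to C$. By Lemma~\ref{lemm:lowest} it is generated by $b+c$ elements, so we can kill it with $b+c$ cells. Start from the given $2$-skeleton and induct.
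\end{proof}

\begin{coro}\label{coro:cheap}
Let $G$ be as in Proposition~\ref{prop:fields}. If $G$ is $2$-cheap, then it is $l$-cheap.
\end{coro}
\begin{proof}
By Proposition~\ref{prop:fields} and Theorem~\ref{theo:bounded}(1), some finite index subgroup has a resolution with $s_l$ at most $\epsilon$ times its index. This property passes to further finite index subgroups. Intersect with a subgroup given by $2$-cheapness and apply Lemma~\ref{lemm:cells}.
\end{proof}

\subsection{Stably free modules}
A stably free module may need a large stabilisation before it becomes free. Cyclic covers reduce this cost, because one stabilising summand can be used many times.

\begin{lemm}\label{lemm:stable}
Let $\phi\colon H\to\ZZ$ be an epimorphism and $P$ a finitely generated stably free $\ZZ H$-module. For $r=L^2$ with $L$ large, there is $s=O(L)$ such that $P\oplus(\ZZ H_r)^s$ is free over $\ZZ H_r$.
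\end{lemm}
\begin{proof}
Write $P$ as the kernel of a surjection $A\colon F\to F'$ of finitely generated free modules, with section $B$, and let $f=\rk F'$. Define levels as in the proof of Theorem~\ref{theo:bounded}. Both $A$ and $B$ change levels by at most some constant $b$. Put $\Lambda=\ZZ H_r$. For $J\subseteq\ZZ/r$, let $F_J$ and $F'_J$ be the free $\Lambda$-submodules spanned by the elements whose levels reduce into $J$.

Divide $\ZZ/r$ into intervals $J_1,\dots,J_L$ of length $L$. Let $I_u$ be $J_u$ with $b$ elements removed from each end, and let $I=\bigcup I_u$. The composite of $A$ with the projection onto $F'_I$ is the direct sum of maps $F_{J_u}\to F'_{I_u}$. These are surjective because $B(F'_{I_u})\subseteq F_{J_u}$. Call their kernels $Q_u$.

The map $A$ sends $\bigoplus Q_u$ onto the free summand of $F'$ complementary to $F'_I$, with kernel $P$. Therefore
\[
P\oplus\Lambda^{2bLf}\cong Q_1\oplus\dots\oplus Q_L.
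\]
Since $Q_u\oplus F'_{I_u}\cong F_{J_u}$, each $Q_u\oplus\Lambda^{Lf}$ is free of rank at least $Lf$. By induction on $u$, the module $Q_1\oplus\dots\oplus Q_u\oplus\Lambda^{Lf}$ is free of rank at least $Lf$. So $s=(2b+1)Lf$ works.
\end{proof}

\section{Presentations of arithmetic lattices}\label{sec:lattices}

Let $q$ be an integral quadratic form of signature $(n,1)$. Its integral orthogonal group gives a lattice $\Gamma_q$ of isometries of $\HH^n$, whose commensurability class depends only on $q$ over $\QQ$. For $n\geq8$, every non-uniform arithmetic lattice is commensurable with some $\Gamma_q$~\cite[Section~6.4]{Morris}.

By Bergeron--Haglund--Wise~\cite{BHW}, geometrically finite subgroups of $\Gamma_q$ are separable, and $\Gamma_q$ virtually embeds in a right-angled Coxeter group. It is therefore virtually RFRS~\cite{Agol08}. For $n\geq3$ its first $L^2$-Betti number vanishes, so by Kielak's theorem~\cite{Kielak} it virtually maps onto $\ZZ$ with finitely generated kernel. By Lemma~\ref{lemm:torus}, it is $1$-cheap.

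Put $q_5=-x_0^2+x_1^2+\dots+x_5^2$.

\begin{theo}\label{theo:presentations}
If $q$ contains $q_5$ as a subform over $\QQ$, then $\Gamma_q$ is $2$-cheap. This applies to every $q$ of signature $(n,1)$ with $n\geq8$.
\end{theo}
\begin{proof}
We prove the last sentence first. By the Hasse--Minkowski theorem, $q$ is isotropic, and so splits off $-x_0^2+x_1^2$. The complement is positive definite of rank $n-1\geq7$. A positive definite rational form of rank at least $4$ represents $1$, so we can split off four further squares.

For the first assertion we induct on $n$. The manifold of~\cite{IMM5} fibres over the circle, and its fibre is the interior of a compact aspherical manifold. Its fundamental group is commensurable with a right-angled reflection group, which is in turn commensurable with $\Gamma_{q_5}$~\cite{ERT}. So Lemma~\ref{lemm:torus} settles the case $n=5$.

Let $n\geq6$, and write $q=q'\perp\langle d\rangle$ over $\QQ$, where $q'$ contains $q_5$. Call a hyperplane $v^\perp\subset\HH^n$ \emph{good} if $v$ is rational and $q|_{v^\perp}\cong q'$ over $\QQ$. Good hyperplanes are dense among all hyperplanes, because $SO(q;\QQ)$ is dense in $SO(q;\RR)$. By induction, their stabilisers in $\Gamma_q$ are $2$-cheap.

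\smallskip\noindent\emph{The arrangement.}
Remove from $\HH^n$ an invariant family of disjoint open horoballs, so that $\Gamma_q$ acts cocompactly on the remainder. Every geodesic line meets this remainder. By compactness and density, there is a union $\mathcal P$ of finitely many orbits of good hyperplanes such that every geodesic line crosses a member of $\mathcal P$ transversely. The family $\mathcal P$ is locally finite.

We claim that the union $Y$ of these hyperplanes is simply connected. Each component of $\HH^n\smallsetminus Y$ is convex, and its closure contains no geodesic line. It therefore has at most one ideal point. Choose a point in each component and, if there is an ideal point, join the two by a ray.

These points and rays form a locally finite family of codimension at least $3$, so their complement is simply connected. Radial projection from the chosen points retracts this complement onto $Y$. This proves the claim.

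\smallskip\noindent\emph{The nerve.}
Non-empty intersections of hyperplanes are convex. By the nerve theorem, the $2$-skeleton $X$ of the nerve of $\mathcal P$ is simply connected.

A simplex of $X$ is given by at most three primitive integral vectors that span a positive definite subspace. Their $q$-values lie in a fixed finite set, so only finitely many Gram matrices occur. Each Gram matrix accounts for finitely many $\Gamma_q$-orbits of tuples~\cite[Theorem~6.9]{BHC}. Hence the action on $X$ is cocompact.

Choose a level $a$ such that $v\not\equiv\pm v'\pmod a$ for the vectors $v,v'$ of one edge in each orbit. The same then holds for all edges. A torsion-free finite index subgroup $G$ of the congruence subgroup of level $a$ therefore fixes pointwise every simplex that it stabilises.

The stabiliser in $G$ of a $j$-simplex is commensurable with the arithmetic lattice of the corresponding intersection of hyperplanes. This intersection has dimension at least $n-j-1$. Thus vertex stabilisers are $2$-cheap, edge stabilisers are $1$-cheap, and stabilisers of triangles are infinite, hence $0$-cheap. All of them are geometrically finite, as are their finite index subgroups. Proposition~\ref{prop:combination} completes the induction.
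\end{proof}

\section{Application to handle decompositions}\label{sec:handles}

In this section $W$ is a compact smooth manifold of dimension $n\geq7$ whose interior is a hyperbolic manifold of finite volume. The boundary may be empty. Put
\[
\pi=\pi_1(W),\qquad k=\lfloor(n-1)/2\rfloor,
\]
so that $k\geq3$ and $2k<n$. Homology is taken with coefficients in $\ZZ\pi$. By Farrell--Jones~\cite{FJ}, we have $\Wh(\pi)=0$.

The components of $\partial W$ are flat manifolds. By Bieberbach's theorem, each is homotopy equivalent to a complex with at most $\beta_n$ cells, where $\beta_n$ depends only on $n$.

\subsection{Handles away from the middle dimension}

\begin{lemm}\label{lemm:thicken}
Let $X$ be a compact $n$-manifold and $A$ a union of boundary components. Let $K$ be obtained from $A$ by attaching finitely many cells of dimension at most $k$, and let $f\colon K\to X$ extend the inclusion. Then $f$ is homotopic to a homotopy equivalence onto a submanifold $X_0$, which is obtained from a collar of $A$ by attaching one $j$-handle for each $j$-cell.
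\end{lemm}
\begin{proof}
Induct on the cells. The submanifold built so far collapses onto the union of $A$ and a polyhedron of dimension at most $k$. Since $2k<n$, general position moves the next cell into the closure of the complement and makes it an embedded disc. A tubular neighbourhood of this disc is the next handle.
\end{proof}

\begin{prop}\label{prop:handles}
Suppose that $\pi$ has a classifying space with $a$ cells of dimension at most $k$, and that $\partial W$ is homotopy equivalent to a complex with $b$ cells. Then $W=W_-\cup V\cup W_+$, where:
\begin{enumerate}
\item $W_-$ is a handlebody, and $W_+$ is built on a collar of $\partial W$; together they have at most $3(a+b)$ handles, all of index at most $k$;
\item $V$ is a cobordism from $\partial_-=\partial W_-$ to the inner boundary $\partial_+$ of $W_+$, and $V$, $\partial_-$ and $\partial_+$ are connected with fundamental group $\pi$;
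\item $V$ has a handle decomposition on $\partial_-$ with handles of indices $k$ and $k+1$ only, and the differential $C_{k+1}\to C_k$ of its handle complex is surjective.
\end{enumerate}
\end{prop}
\begin{proof}
Using a mapping cylinder, the pair $(W,\partial W)$ has a relative CW model with at most $a+b$ cells of dimension at most $k$. Lemma~\ref{lemm:thicken} gives $W_+$ with at most $a+b$ handles, such that $(W,W_+)$ is $k$-connected. Let $W'$ be the closure of its complement. Up to a collar, $W$ is obtained from $W'$ by attaching the dual handles, which have index at least $n-k\geq k+1$. So $(W,W')$ is $k$-connected.

The $k$-skeleton $K$ of the given classifying space therefore maps to $W'$, and this map is $(k-1)$-connected. The exact sequence
\[
H_{k+1}(W,W')\to H_k(W',K)\to H_k(W,K)=0
\]
shows that $H_k(W',K)$ is generated by $a+b$ elements. By the relative Hurewicz theorem, attaching that many $k$-cells to $K$ makes the map $k$-connected. Lemma~\ref{lemm:thicken} now gives $W_-\subset W'$, with $(W',W_-)$ $k$-connected. This proves (1).

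Let $V$ be the closure of $W'\smallsetminus W_-$. All dual handles have index at least $4$, which gives (2). By excision, $H_j(V,\partial_-)=H_j(W',W_-)=0$ for $j\leq k$. Let $W''$ be the closure of $W\smallsetminus W_-$. The exact sequence
\[
H_{j+1}(W,W'')\to H_j(V,\partial_+)\to H_j(W,W_+)
\]
gives $H_j(V,\partial_+)=0$ for $j\leq n-k-2$, since $n-k-2\leq k$.

Thus $(V,\partial_-)$ is $k$-connected and $(V,\partial_+)$ is $(n-k-2)$-connected. Handle trading~\cite{Wall}, first from below and then from above, removes all handles of index less than $k$ or greater than $k+1$. The differential is surjective because $H_k(V,\partial_-)=0$.
\end{proof}

\subsection{The middle dimension}
In the situation of Proposition~\ref{prop:handles}, let $h$ be the number of handles of $W_-$ and $W_+$, and let $P$ be the kernel of $C_{k+1}\to C_k$. This module is finitely generated and stably free. Computing $\chi(W)$ from the handles gives $\rk P\leq|\chi(W)|+h$.

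\begin{lemm}\label{lemm:middle}
If $P\oplus(\ZZ\pi)^s$ is free, then $W$ has a handle decomposition with at most $|\chi(W)|+2h+2s$ handles.
\end{lemm}
\begin{proof}
Introduce $s$ cancelling pairs of indices $k$ and $k+1$, and regard the new $k$-handles as part of $W_-$. The differential of the remaining cobordism is still surjective, and its kernel $P\oplus(\ZZ\pi)^s$ is free. A basis of the kernel, together with lifts of the basis of $C_k$, is a basis in degree $k+1$.

Since $\Wh(\pi)=0$, this basis is realised by handle slides and changes of lifts and orientations, after introducing further cancelling pairs. As $3\leq k\leq n-4$, the Whitney trick then cancels all the $k$-handles of the remaining cobordism, exactly as in the proof of the $s$-cobordism theorem~\cite[Chapter~1]{Lueck}. This leaves $\rk P+s$ handles of index $k+1$. Turning $W_+$ upside down, we obtain a decomposition of $W$ with $h+2s+\rk P$ handles.
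\end{proof}

\subsection{Asymptotic Morse numbers}

\begin{theo}\label{theo:criterion}
Let $M$ be a closed or cusped hyperbolic manifold of finite volume and dimension $n\geq7$, with virtually RFRS fundamental group. Then $\mu_\infty(M)=|\chi(M)|$ if and only if $\pi_1(M)$ is $2$-cheap.
\end{theo}
\begin{proof}
Suppose that $\pi_1(M)$ is $2$-cheap. Since $k<n/2$, Theorem~\ref{theo:chen} and Corollary~\ref{coro:cheap} show that it is $k$-cheap. By residual finiteness, we can also make the cusp subgroups have arbitrarily large images in a finite quotient. The number of cusps of the corresponding cover, and of all its further covers, is then an arbitrarily small multiple of the degree.

So for every $\epsilon>0$ there is a cover $W$, of degree $d$ and with RFRS fundamental group $\pi$, to which Proposition~\ref{prop:handles} applies with $a+b\leq\epsilon d$. Choose an epimorphism $\pi\to\ZZ$, and let $W_r$ be the associated cyclic cover of degree $r=L^2$. The decomposition of $W$ lifts to $W_r$. This multiplies $h$ by $r$ and replaces $P$ by its restriction. Lemmas~\ref{lemm:stable} and~\ref{lemm:middle} give a decomposition of $W_r$ with at most
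\[
rd\,|\chi(M)|+6\epsilon rd+O(\sqrt r)
\]
handles. Dividing by $rd$, and letting first $r\to\infty$ and then $\epsilon\to0$, we obtain $\mu_\infty(M)\leq|\chi(M)|$. The opposite inequality is immediate.

Conversely, suppose that a cover of degree $d$ has at most $(|\chi(M)|+\epsilon)d$ handles. If $n$ is odd, then $\chi(M)=0$. If $n$ is even, then the $L^2$-Morse inequalities show that at least $|\chi(M)|d$ of the handles have index $n/2>2$. In both cases, at most $\epsilon d$ handles have index at most $2$.
\end{proof}

\begin{theo}\label{theo:main}
Let $M$ be a non-compact arithmetic hyperbolic manifold of dimension $n\geq8$. Then $\mu_\infty(M)=|\chi(M)|$.
\end{theo}
\begin{proof}
The group $\pi_1(M)$ is commensurable with some $\Gamma_q$, and hence is virtually RFRS. It is $2$-cheap by Theorem~\ref{theo:presentations}, so Theorem~\ref{theo:criterion} applies.
\end{proof}

\subsection{Boundedly many handles in dimension seven}

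\begin{theo}\label{theo:seven}
Let $M$ be a hyperbolic $7$-manifold whose fundamental group is commensurable with $O(7,1;\ZZ)$. Then $M$ has finite covers of arbitrarily large degree and uniformly bounded Morse number.
\end{theo}
\begin{proof}
Italiano--Martelli--Migliorini~\cite{IMM8} construct a hyperbolic $7$-manifold whose fundamental group maps onto $\ZZ$ with finitely presented kernel. It is built from a right-angled polytope whose reflection group is commensurable with $O(7,1;\ZZ)$~\cite{ERT}. By Theorem~\ref{theo:chen}, all agrarian Betti numbers vanish in this commensurability class.

Proposition~\ref{prop:fields} therefore gives an orientable finite cover $W$ of the compact core of $M$, with fundamental group $H$, together with an integer $m$ and an epimorphism $\phi\colon H\to\ZZ$. The kernel $N$ is finitely presented and of type $\FP_9(R)$ for every $R\in\cR_m$. Let $W_r$ be the cover corresponding to $H_r$.

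No cusp subgroup lies in $N$. Otherwise the infinite cyclic cover would have infinitely many compact boundary components. Their classes would be linearly independent in $H_6(N;\QQ)$, which is finite-dimensional. Hence $W_r$ has a bounded number of boundary components.

By Lemma~\ref{lemm:torus}, Theorem~\ref{theo:bounded}(1) and Lemma~\ref{lemm:cells}, the group $H_r$ has a classifying space with a bounded number of cells of dimension at most $3$. So Proposition~\ref{prop:handles} applies to $W_r$ with $h$ bounded.

The handle complex of $V$ is homotopy equivalent to $P$, placed in degree $4$. Up to homotopy, it is also obtained by two mapping cones from the chain complex of $W_r$, the handle complex of $W_-$ and the dual handle complex of $W_+$. By Theorem~\ref{theo:bounded}(2), all three are homotopy equivalent to finite free complexes of bounded rank. Comparing odd and even terms shows that $P\oplus(\ZZ H_r)^s$ is free for some bounded $s$. Since $\chi(W_r)=0$, Lemma~\ref{lemm:middle} bounds the number of handles of $W_r$ independently of $r$.
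\end{proof}

\end{document}
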